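\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\title{The top of the non-tempered spectrum\\ for discrete subgroups of $SL(d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\proof}{\noindent{\it Proof.}\quad}
\newcommand{\hB}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Ree}{\mathrm{Re}\,}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ga}{\mathfrak{g}}
\newcommand{\ha}{\mathfrak{h}}
\newcommand{\la}{\mathfrak{l}}
\newcommand{\na}{\mathfrak{n}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\sla}{\mathfrak{sl}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
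\newtheorem{kor}[prop]{Corollary}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the non-tempered part of $L^2(\Gamma\backslash G)$, where $\Gamma$ is a discrete subgroup of a simple Lie group $G$ and may have infinite covolume. For convex cocompact groups in real rank one, Bunke and Olbrich \cite{BO1} described this part by invariant distributions on the limit set. It contributes discrete terms to the trace formula proposed in \cite{BO2}, and its distance from the tempered spectrum is measured by the critical exponent. In higher rank it is not even known which distances are possible. For $G=SL(d)$ we answer this question in the upper half of the range, and we identify the groups that occur there. We make no finiteness assumption on $\Gamma$.

Let $\F=\R$ or $\C$, $V=\F^d$ with $d\ge 4$, and $G=SL(V)$. Let $\mu$ be the Cartan projection and $\rho$ the half-sum of the positive roots. The normalized critical exponent of a discrete subgroup $\Gamma\subset G$ is
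$$\theta(\Gamma):=\inf\Big\{s>0\ \Big|\ \sum_{\gamma\in\Gamma}\ee^{-2s\rho(\mu(\gamma))}<\infty\Big\}\ .$$
Lattices have $\theta=1$, and $L^2(\Gamma\backslash G)$ is tempered exactly if $\theta(\Gamma)\le 1/2$ (see \cite{LWW}). The obvious examples with large exponent are lattices in the groups
$$S(E,F):=\{g\in G\mid (g-1)V\subset E,\ (g-1)F=0\}\ ,$$
where $E,F\subset V$ are subspaces. Such a group is the semidirect product of a block $SL(m,\F)$, $m\ge \dim E-\dim F$, with a unipotent group.

Our main result, Theorem \ref{main}, says that these examples account for all large exponents. Put $\theta_d:=\frac34$ for odd $d$ and $\theta_d:=\frac34+\frac1{4d-4}$ for even $d$. {\em If $\theta(\Gamma)>\theta_d$, then $\Gamma$ contains a lattice of some $S(E,F)$, and}
\begin{equation}\label{values}
\theta(\Gamma)=\frac{d+k-2}{2d-2}\ ,\qquad k=\dim E-\dim F\ge \frac{d+3}{2}\ .
\end{equation}
Thus above $\theta_d$ the exponent takes only finitely many values, and fast growth alone forces $\Gamma$ to contain a lattice in a large subgroup of higher rank.

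All other groups satisfy bounds which do not deteriorate as $d\to\infty$ (Corollary \ref{kor1}). This applies to every discrete free group, and to every subgroup of infinite index in a cocompact lattice defined by a division algebra of degree $d$. For such groups and odd $d$, the representation $L^2(\Gamma\backslash G)$ is almost $L^4$, and the bottom of the spectrum of the locally symmetric space is at least $3/4$ of that of the symmetric space. Corollary \ref{kor2} is an arithmetic application. A subgroup of $SL(d,\Z)$ has $O(T^{d(3d-2)/4+\epsilon})$ elements of norm at most $T$, unless it contains a conjugate of a finite index subgroup of $SL(k,\Z)$ with $2k\ge d+3$.

The first gap below the exponent of a lattice was found by Corlette \cite{Co} for $Sp(n,1)$ and $F_4^{-20}$; see also \cite{Ol}. In higher rank such gaps are due to Leuzinger \cite{Le} and Quint \cite{Qu}. They rest on property (T). With the optimal decay estimates of Oh \cite{Oh} one obtains $\theta(\Gamma)\le 1-\frac1{2d-2}$ in infinite covolume, which is the first of the gaps in (\ref{values}). We know of no earlier result that produces further gaps for general discrete subgroups. Temperedness is known under restrictions on the limit cone \cite{LWW}, while Fraczyk and Oh \cite{FO} constructed Zariski dense non-tempered subgroups of $SO(n,2)$. That lattices in subgroups produce non-tempered spectrum is the principle of Burger, Li and Sarnak \cite{BLS}; for the resulting exponents see \cite{BK}. Our theorem is a converse.

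The proof starts from Vogan's classification of the unitary dual. It implies that, along a suitable singular ray, the slowest matrix coefficients of $L^2(\Gamma\backslash G)$ decay at an exact exponential rate. Their leading terms at the two ends of the ray are positive measures, both invariant under $SL(2)\times SL(2)$. We multiply these measures as in the Bowen--Margulis--Sullivan construction and show that the product has finite, non-zero mass. Ratner's theorem then gives a closed orbit, and an entropy estimate identifies it.

The closest predecessors of this argument are \cite{EFLO} and \cite{FL}. There a Zariski dense group is shown to be a lattice if one {\em assumes} that it has a square integrable ground state or a finite Bowen--Margulis--Sullivan measure. The idea of applying measure rigidity to such a measure is taken from \cite{FL}. In the present paper a finite measure is obtained from the growth rate alone. We do not determine the possible exponents between $1/2$ and $\theta_d$.

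\section{The exponent $\theta$ and the spherical spectrum}

\subsection{Notation}

Dimensions and tensor products are taken over $\F$, and $e_\F:=\dim_\R\F$. Let $v_1,\dots,v_d$ be the standard basis of $V$. Let $K$ be $SO(d)$ or $SU(d)$, and let $N_0$ be the group of unipotent upper triangular matrices. We put $\aaa:=\{X\in\R^d\mid\sum X_i=0\}$ and write $\exp X$ for the diagonal matrix with entries $\ee^{X_i/e_\F}$. With this convention $\Ad(\exp X)$ multiplies volumes in the root space $(i,j)$ by $\ee^{X_i-X_j}$ for both fields.

We identify $\aaa^*_\C$ with $\{\lambda\in\C^d\mid \sum\lambda_i=0\}$, so that $\rho=(\frac{d-1}2,\frac{d-3}2,\dots,\frac{1-d}2)$. A real vector is {\em dominant} if its entries do not increase. The dominant vector $\mu(g)$ and the vector $I(g)$ are defined by $g\in K\exp(\mu(g))K$ and $g\in K\exp(I(g))N_0$. We set
\begin{equation}\label{pl}
p_\lambda(g):=\ee^{(\lambda-\rho)(I(g))}=\prod_{i=1}^{d-1}\|g(v_1\wedge\dots\wedge v_i)\|^{e_\F(\lambda_i-\lambda_{i+1}-1)}\ .
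\end{equation}
The spherical function $\varphi_\lambda(g):=\int_Kp_\lambda(gu)\,du$ is symmetric in the entries of $\lambda$. We always order them so that $\Ree\lambda$ is dominant. Then, with constants $C,D$ depending only on $G$,
\begin{equation}\label{hc}
|\varphi_\lambda(g)|\le C(1+|\mu(g)|)^D\,\ee^{(\Ree\lambda-\rho)(\mu(g))}
\end{equation}
(see \cite{Kn}, Ch.~VII).

Throughout, $\Gamma\subset G$ is discrete and $Z:=\Gamma\backslash G$ carries the metric induced by a left-invariant Riemannian metric on $G$. We write $R(g)f(x):=f(xg)$, and $P_K$ is the average over $K$.

\subsection{The groups $S(E,F)$}\label{sef}

The Lie algebra of $S(E,F)$ consists of the traceless elements of $E\otimes F^\perp\subset V\otimes V^*$. Let $m:=\dim E-\dim(E\cap F)$. After conjugation we have
$$E=\langle v_1,\dots,v_m\rangle\oplus(E\cap F)\ ,\qquad F^\perp=\langle v_1^*,\dots,v_m^*\rangle\oplus(E+F)^\perp\ .$$
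Then $S(E,F)$ is the semidirect product of the upper left block $SL(m,\F)$ with a connected unipotent group. If $m\ge2$, its Lie algebra is generated by $\sla(m,\F)$ and the elements $v\otimes v_i^*$, $v_i\otimes\xi$, where $i\le m$, $v\in E\cap F$, $\xi\in(E+F)^\perp$. Each of these elements is contracted by a diagonal matrix in $SL(m,\F)$. By Mautner's lemma, a vector of a unitary representation of $S(E,F)$ which is fixed by $SL(m,\F)$ is fixed by the whole group. So $S(E,F)$ has property (T) if $m\ge3$.

\begin{lem}\label{lower}
Let $k=\dim E-\dim F\ge2$. If $\Gamma$ contains a lattice $\Delta$ of $S(E,F)$, then $\theta(\Gamma)\ge\frac{d+k-2}{2d-2}$.
\end{lem}
\proof
Conjugation does not change $\theta$, so we may use the normal form above. Then $b_r:=\exp(r(1,-1,0,\dots,0))$ belongs to $H:=S(E,F)$. On the sum of its expanding eigenspaces in the Lie algebra of $H$ it multiplies volumes by $\ee^{hr}$, where
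$$h=2+(\dim E-2)+(\dim F^\perp-2)=d+k-2\ .$$
Let $B\subset H$ be a small neighbourhood of $1$. By the mean ergodic theorem on $\Delta\backslash H$ there are $c>0$ and arbitrarily large $r$ with
$$\sum_{\gamma\in\Delta}\vol_H(Bb_r\cap\gamma B)\ge c\ .$$
Each term is at most $\vol_H(B^{-1}B\cap b_{-r}B^{-1}Bb_r)=O(\ee^{-hr})$. Hence $Bb_rB^{-1}$ contains at least $c'\ee^{hr}$ elements of $\Delta$. They satisfy $2\rho(\mu(\gamma))=(2d-2)r+O(1)$, so the series defining $\theta$ diverges for $s<h/(2d-2)$.
\hB

\subsection{The spherical spectrum}

For $l\ge1$ and $z\in\C$ the {\em string} $[l,z]$ is the sequence $z+\frac{l-1}2,z+\frac{l-3}2,\dots,z-\frac{l-1}2$. Its length is $l$. We use the following spherical case of the classification of the unitary dual of $GL(d,\F)$.

\begin{theorem}[Vogan \cite{Vo}, see also \cite{Ta}]\label{vogan}
If $\varphi_\lambda$ is positive definite, then the entries of $\lambda$ can be partitioned into single strings $[l,z]$ with $\Ree z=0$ and pairs of strings $[l,z]$, $[l,-\bar z]$ with $0<\Ree z<1/2$.
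\end{theorem}

Let $k(\lambda)$ be the greatest length of a string in such a partition. The spectral theorem for the commutative algebra of bi-$K$-invariant functions provides a projection-valued measure $\cE$ on the set of these $\lambda$ such that
\begin{equation}\label{spec}
P_KR(g)f=\int\varphi_\lambda(g)\,\cE(d\lambda)f\ ,\qquad f\in L^2(Z)^K\ .
\end{equation}

\begin{ddd}
$k_\Gamma$ is the largest integer $k$ with $\cE(\{\lambda\mid k(\lambda)=k\})\ne0$.
\end{ddd}

\subsection{An estimate}

\begin{lem}\label{dom}
Let $k$ be an integer with $d/2<k\le d$, and put $\eta_k:=\frac{k-1}{d-1}$. If $k(\lambda)\le k$, then $\Ree\lambda(X)\le\eta_k\,\rho(X)$ for all dominant $X\in\aaa$.
\end{lem}
\proof
We must show that the sum of any $j$ entries of $\Ree\lambda$ is at most $\eta_k\,j(d-j)/2$. For $|t|\le1/2$ the vector $([l,t],[l,-t])$ is a convex combination of its values at $t=\pm1/2$. Both are permutations of $([l+1,0],[l-1,0])$, and $2l\le d$ implies $l+1\le k$. So we may assume that $\Ree\lambda$ is a union of strings $[l,0]$ with $l\le k$.

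Mark the $j$ chosen entries. If a string has $p$ marked and $q$ unmarked entries, then the marked ones have sum at most $pq/2$. It therefore suffices to prove the following. If $d$ objects, $j$ of them marked, are divided into blocks of size at most $k$, then
$$\sum_{\rm blocks}pq\le\eta_k\,j(d-j)\ .$$

Let $(p,q)$ and $(p',q')$ be blocks with $p+q\ge p'+q'>0$. Moving a marked object from the second block to the first changes the sum by $q-q'$, and moving an unmarked one changes it by $p-p'$. At least one available move does not decrease the sum. We may thus fill the largest block up to size $k$ and then merge all the others.

Now $p+q=k$ and $p'+q'=l:=d-k\le k-1$. By symmetry let $p\le q$. Then
\begin{align*}
(k-1)(p+p')(q+q')-(d-1)(pq+p'q')
&=lp(p-1)+(k-1)p'(q-p)-lp'q'\\
&\ge l\big(p(p-1)+p'(q-p-q')\big)\\
&\ge l(p-p')(p-p'-1)\ \ge\ 0\ ,
\end{align*}
where we used $q-p-q'\ge1-2p+p'$.
\hB

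\begin{kor}\label{upper}
Let $d/2<k\le d$ and $k_\Gamma\le k$. Then:
\begin{enumerate}
\item $\theta(\Gamma)\le\frac{d+k-2}{2d-2}$.
\item If $k<d$, then the matrix coefficients of functions in $C_c(Z)$ belong to $L^p(G)$ for all $p>\frac{2d-2}{d-k}$.
\item The bottom of the spectrum of the Laplacian satisfies $\lambda_0(\Gamma\backslash G/K)\ge(1-\eta_k^2)\,\lambda_0(G/K)$.
\end{enumerate}
\end{kor}
\proof
Every function in $C_c(Z)$ is dominated by a $K$-invariant one. By (\ref{hc}), (\ref{spec}) and Lemma \ref{dom}, the matrix coefficients are therefore
$$O\big((1+|\mu(g)|)^D\ee^{-(1-\eta_k)\rho(\mu(g))}\big)\ .$$
The Haar density in Cartan coordinates is $O(\ee^{2\rho(\mu)})$. This gives the second assertion.

Let $0\ne\chi\in C_c(G)$ be non-negative and $f(x):=\sum_\gamma\chi(\gamma x)$. Unfolding gives
$$\int_G\ee^{-2s\rho(\mu(g))}\langle R(g)f,f\rangle\,dg\ \ge\ c\sum_{\gamma\in\Gamma}\ee^{-2s\rho(\mu(\gamma))}\ .$$
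The left-hand side is finite for $2s>1+\eta_k$. This is the first assertion.

Finally, up to normalization, the Laplacian acts at $\lambda$ by the real number $|\rho|^2-\sum\lambda_i^2\ge|\rho|^2-|\Ree\lambda|^2$. Lemma \ref{dom} with $X=\Ree\lambda$ shows that $|\Ree\lambda|\le\eta_k|\rho|$.
\hB

\section{Asymptotic computations and invariant measures}\label{asy}

\subsection{Motivation}

In this section and the next we put $k:=k_\Gamma$ and assume
\begin{equation}\label{ass}
2k\ge d+3\ .
\end{equation}
In particular $k\ge4$. If $k(\lambda)=k$, then the long string is a single string $[k,z]$ with $\Ree z=0$. The real parts of the other entries have absolute value at most $\frac{d-k-1}2\le\frac{k-3}2-\frac12$. So the first two and the last two entries of $\lambda$ come from the long string. With
$$X_0:=(1,1,0,\dots,0,-1,-1)\ ,\qquad \tau:=2(d-k)\ ,$$
we obtain
\begin{equation}\label{rigid}
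(\rho-\lambda)(X_0)=\tau\ ,\qquad\lambda_1-\lambda_2=\lambda_{d-1}-\lambda_d=1\ ,\qquad\Ree\lambda-\tfrac12X_0\ \mbox{ is dominant}\ .
\end{equation}
The first equation says that all these $\lambda$ have the same exponent along $X_0$, although they may form continuous spectrum. They will therefore behave like a single eigenvalue. The second equation will produce invariance.

Let $a_r:=\exp(rX_0)$. We write $V=V_+\oplus V_0\oplus V_-$ for its eigenspaces, where $V_+=\langle v_1,v_2\rangle$ and $V_-=\langle v_{d-1},v_d\rangle$. Let $M$ be the centralizer of the group $\{a_r\}$. Let $P=MN$ and $\bar P=M\bar N$ be the upper and lower block triangular groups. We put $K_M:=K\cap M$ and let $\rho_P$ be the half-sum of the roots of $N$. The group
$$L:=SL(V_+)\times SL(V_-)$$
is normal in $M$, and its centralizer $C_G(L)$ is contained in $M$. There is $w\in K$ which normalizes $L$ and satisfies $wa_rw^{-1}=a_{-r}$.

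\subsection{Spherical functions along the ray}

The following is a form of Langlands' lemma on leading coefficients (compare \cite{Kn}, Ch.~VII). We include the proof because we need uniformity in $\lambda$.

\begin{lem}\label{lead}
For $k(\lambda)\le k$ and $r\ge0$ the functions $g\mapsto\ee^{\tau r}\varphi_\lambda(ga_r)$ are bounded on compact sets, uniformly in $\lambda$ and $r$. As $r\to\infty$ they converge pointwise to a right $L$-invariant function $\Phi_\lambda$. If $k(\lambda)=k$, then $\Phi_\lambda(1)\ne0$.
\end{lem}
\proof
If $k(\lambda)<k$, then Lemma \ref{dom} applies with $k-1$ in place of $k$. Since $\rho(X_0)=2(d-2)$, it gives
$$(\rho-\Ree\lambda)(X_0)\ge2(d-2)-2(k-2)\frac{d-2}{d-1}>\tau\ .$$
By (\ref{hc}) the assertion holds with $\Phi_\lambda=0$.

Let $k(\lambda)=k$. For $\bar n\in\bar N$ write $\bar n=u(\bar n)y(\bar n)n$ with $u(\bar n)\in K$, $n\in N$, and $y(\bar n)\in M$ positive definite. For a right $K_M$-invariant function $\psi$ on $K$ and the appropriate Haar measure on $\bar N$ we have
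$$\int_K\psi(u)\,du=\int_{\bar N}\psi(u(\bar n))\,\ee^{-2\rho_P(I(\bar n))}d\bar n\ .$$
Put $\bar n_r:=a_r\bar na_{-r}$. The function $p_\lambda$ is right $N$-invariant, and $p_\lambda(xa_r)=\ee^{-\tau r}p_\lambda(x)$ by (\ref{rigid}). Hence
\begin{equation}\label{int}
\ee^{\tau r}\varphi_\lambda(ga_r)=\int_{\bar N}\int_{K_M}p_\lambda\big(g\,\bar n_r\,y(\bar n)^{-1}u\big)\,du\ \ee^{-2\rho_P(I(\bar n))}d\bar n\ .
\end{equation}

We look for an integrable majorant. For $y\in M$ the vector $\zeta=y(v_1\wedge\dots\wedge v_i)$ lies in the top eigenspace of $a_r$ on $\Lambda^iV$. The vector $\bar n\zeta-\zeta$ lies in the sum of the other eigenspaces, and these are mutually orthogonal. Therefore $\|\zeta\|\le\|\bar n_r\zeta\|\le\|\bar n\zeta\|$. For dominant $\nu$ this means
$$\nu(I(y))\le\nu(I(\bar n_ry))\le\nu(I(\bar ny))\ .$$
Let $\xi:=X_0/2$. We apply these inequalities to the dominant vectors $\Ree\lambda-\xi$ and $\rho-\xi$, with $y=y(\bar n)^{-1}u$. Since $I(\bar ny)=0$, we get
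$$|p_\lambda(g\bar n_ry)|\le C(g)\,|p_\lambda(\bar n_ry)|\le C(g)\,p_\xi(y)\ .$$
Here $C(g)$ is locally bounded and independent of $\lambda$.

For $\nu\in\{\xi,\lambda\}$, the symmetry $\varphi^M_\nu(y^{-1})=\varphi^M_{-\nu}(y)$ of the spherical functions of $M$ and the $K_M$-invariance of $d\bar n$ give
$$\int_{\bar N}\int_{K_M}p_\nu\big(y(\bar n)^{-1}u\big)\,du\ \ee^{-2\rho_P(I(\bar n))}d\bar n=\int_{\bar N}\ee^{-(\nu+\rho)(I(\bar n))}d\bar n=:c(\nu)\ .$$
By the Gindikin--Karpelevich formula (\cite{He}, Ch.~IV, \S6), $c(\nu)$ converges absolutely and is non-zero whenever $\Ree(\nu_i-\nu_j)>0$ for all roots $(i,j)$ of $N$. This holds for both choices of $\nu$.

So the majorant is integrable, and we may replace $\bar n_r$ in (\ref{int}) by its limit $1$. In particular $\Phi_\lambda(1)=c(\lambda)\ne0$. By (\ref{rigid}) the factors $i=1$ and $i=d-1$ in (\ref{pl}) are trivial. Thus $p_\lambda$ is right $L$-invariant. Since $L$ is normal in $M$, so is $\Phi_\lambda$.
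\hB

\subsection{The leading terms as measures}

By (\ref{spec}) and Lemma \ref{lead}, the operators $\ee^{\tau r}P_KR(ga_r)$ converge strongly on $L^2(Z)^K$ for each $g$. For $g=1$ the limit is
$$T:=\int\Phi_\lambda(1)\,\cE(d\lambda)\ .$$
It preserves non-negative functions, and it is non-zero by the definition of $k_\Gamma$.

Let $f:=\ee^{-c\,{\rm dist}}$, where ${\rm dist}$ is the distance from a fixed point of $\Gamma\backslash G/K$ and $c$ is so large that $f\in L^2(Z)^K$. Every compactly supported continuous function is dominated by a multiple of $f$. Hence $Tf\ne0$, and
\begin{equation}\label{pos}
\langle Tf,f\rangle>0\ .
\end{equation}
For $r\ge0$ we define $f_r^\pm:=\ee^{\tau r}R(a_{\pm r})f$.

\begin{lem}\label{beta}
There are Radon measures $\beta^\pm$ on $Z$ such that, for all $l\in L$ and $t\in\R$,
$$R(la_t)f_r^\pm\,dx\longrightarrow\ee^{\mp\tau t}\beta^\pm\qquad\mbox{vaguely as }r\to\infty\ .$$
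Moreover, $P_KR(la_t)f^\pm_r$ converges in $L^2(Z)$.
\end{lem}
\proof
We have $f_r^-=R(w)f_r^+$ and $R(a_t)f_r^+=\ee^{-\tau t}f^+_{r+t}$. So it suffices to treat $\psi_r:=R(l)f_r^+$. We have already seen that $P_K\psi_r$ converges in $L^2$. In particular the measures $\psi_r\,dx$ are uniformly bounded on compact sets.

Let $P_\sigma$ be the projection onto a $K$-type $\sigma$. Since $\psi_r\ge0$, we have $|P_\sigma\psi_r|\le(\dim\sigma)^2P_K\psi_r$. Thus $P_\sigma\psi_r$ is bounded in $L^2$. It lies in the closed span of the vectors $R(g)v$ with $g\in G$ and $v\in L^2(Z)^K$. Its scalar product with $R(g)v$ is a weighted average over $u\in K$ of
$$\int\ee^{\tau r}\varphi_\lambda(g^{-1}ula_r)\,\langle\cE(d\lambda)f,v\rangle\ .$$
By Lemma \ref{lead} this converges boundedly to a limit independent of $l$. So $P_\sigma\psi_r$ has a weak limit independent of $l$.

It follows that $\int\chi\psi_r\,dx$ has a limit independent of $l$ for every $K$-finite $\chi\in C_c(Z)$. A general $\chi\in C_c(Z)$ is a uniform limit of such functions with support in a fixed compact set.
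\hB

\subsection{The product measure}

The measures $\beta^+$ and $\beta^-$ may be singular, but they are regular in complementary directions. This allows us to multiply them.

For $q\in G$ near $1$ define $\bar n(q)\in\bar N$, $m(q)\in M$ and $n(q)\in N$ by
$$q\in\bar n(q)\,m(q)N\ ,\qquad q\in n(q)\bar P\ .$$
These are local coordinates on $G$. For small $\epsilon>0$ let $Q_\epsilon$ be the set which corresponds to the product $\bar N_\epsilon\times M_\epsilon\times N_\epsilon$ of open $\epsilon$-balls. We put
$$A_\epsilon\psi(x):=\frac1{\vol(Q_\epsilon)}\int_{Q_\epsilon}\psi(xq)\,dq\ .$$
The function $\log f$ is Lipschitz. For $r\ge0$, conjugation by $a_{-r}$ does not expand $P$, and conjugation by $a_r$ does not expand $\bar P$. Hence, uniformly in $x\in Z$, $r\ge0$ and $q\in Q_\epsilon$,
\begin{equation}\label{slow}
f_r^+(xq)=\ee^{O(\epsilon)}f_r^+(x\bar n(q))\ ,\qquad f_r^-(xq)=\ee^{O(\epsilon)}f_r^-(xn(q))\ .
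\end{equation}
On $Q_\epsilon$ the Haar measure is a product measure up to a factor $\ee^{O(\epsilon)}$. We conclude that
\begin{equation}\label{prod}
A_\epsilon(f_r^+f_r^-)=\ee^{O(\epsilon)}\,A_\epsilon f_r^+\cdot A_\epsilon f_r^-\ .
\end{equation}

\begin{prop}\label{omega}
As $r\to\infty$, the measures $f_r^+f_r^-\,dx$ converge weakly to a finite non-zero measure $\omega$ on $Z$. It is invariant under $L$ and under all $a_t$.
\end{prop}
\proof
The total masses are $\ee^{2\tau r}\langle R(a_{2r})f,f\rangle$. They converge to the positive number (\ref{pos}).

Fix $\epsilon$. The boundary of $Q_\epsilon$ has Haar measure zero. By Fubini's theorem, almost all of its left translates are null sets for the lifts of $\beta^\pm$ to $G$. So Lemma \ref{beta} implies that $A_\epsilon f_r^\pm$ converges almost everywhere to a function $A_\epsilon\beta^\pm$, which depends only on $\beta^\pm$, and linearly so.

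Choose a non-negative bi-$K$-invariant $\chi_\epsilon\in C_c(G)$ which is at least $1/\vol(Q_\epsilon)$ on $Q_\epsilon$. Then
\begin{equation}\label{maj}
0\le A_\epsilon f_r^\pm\le R(\chi_\epsilon)f_r^\pm=R(\chi_\epsilon)P_Kf_r^\pm\ .
\end{equation}
The right-hand side converges in $L^2$. By Vitali's theorem $A_\epsilon f_r^\pm$ converges in $L^2$, too. Hence
$$A_\epsilon f_r^+\cdot A_\epsilon f_r^-\longrightarrow w_\epsilon:=A_\epsilon\beta^+\cdot A_\epsilon\beta^-\qquad\mbox{in }L^1(Z)\ .$$

Let $\chi$ be a $1$-Lipschitz function on $Z$ with $|\chi|\le1$. For $\psi\in L^1(Z)$ we have $\int\chi(\psi-A_\epsilon\psi)\,dx=O(\epsilon)\|\psi\|_1$. Together with (\ref{prod}) this gives
\begin{equation}\label{appr}
\limsup_{r\to\infty}\Big|\int\chi f_r^+f_r^-\,dx-\int\chi w_\epsilon\,dx\Big|\le C\epsilon\ ,
\end{equation}
where $C$ is independent of $\chi$ and $\epsilon$. It follows that $\int\chi f_r^+f_r^-\,dx$ converges, and that its limit is $\lim_{\epsilon\to0}\int\chi w_\epsilon\,dx$.

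Now apply (\ref{appr}) to functions $\chi\ge0$ which vanish on a large compact set and equal $1$ outside a larger one. Since $w_\epsilon\in L^1$, no mass escapes to infinity. Thus the limit is a measure $\omega$ of mass $\langle Tf,f\rangle$.

For $g=la_t$ the same argument applies to the functions $R(g)f_r^\pm=\ee^{\tau r}R(a_{\pm r})R(g)f$, because $\log R(g)f$ is again Lipschitz. By Lemma \ref{beta} this replaces $\beta^\pm$ by $\ee^{\mp\tau t}\beta^\pm$, which leaves $w_\epsilon$ unchanged. So $R(g)(f_r^+f_r^-)\,dx$ also converges to $\omega$, and $\omega$ is $g$-invariant.
\hB

\subsection{An entropy estimate}

We fix a small $\epsilon$. For $r\in\R$ let $Q(r):=Q_\epsilon\cap a_rQ_\epsilon a_{-r}$. We put
$$h:=2\rho(X_0)-\tau=2(d+k-4)\ .$$

\begin{lem}\label{bowen}
For every compact $Z_0\subset Z$ there is $C$ such that $\omega(xQ(r))\le C\ee^{-h|r|}$ whenever $x$ and $xa_r$ belong to $Z_0$.
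\end{lem}
\proof
By symmetry let $r\ge0$. If $q\in Q(r)$, then $\bar n(q)\in a_r\bar N_\epsilon a_{-r}$. By (\ref{slow}) we obtain for $t\ge r$
$$\int_{Q(r)}(f_t^+f_t^-)(xq)\,dq\le C\int_{a_r\bar N_\epsilon a_{-r}}f_t^+(x\bar n)\,d\bar n\ \int_{N_\epsilon}f_t^-(xn)\,dn\ .$$
The first integral on the right equals
$$\ee^{-2\rho(X_0)r}\int_{\bar N_\epsilon}f_t^+(xa_r\bar na_{-r})\,d\bar n=\ee^{-hr}\int_{\bar N_\epsilon}f^+_{t-r}(xa_r\bar n)\,d\bar n\ .$$
Using (\ref{slow}) again, we bound the product by $C\ee^{-hr}A_\epsilon f^+_{t-r}(xa_r)\,A_\epsilon f_t^-(x)$. By (\ref{maj}) the functions $A_\epsilon f_s^\pm$ are bounded on $Z_0$, uniformly in $s\ge0$. Since $xQ(r)$ is open, the bound passes to the limit $t\to\infty$.
\hB

\section{Closed orbits}

\subsection{An application of Ratner's theorem}

We use two results of Ratner \cite{Ra}, both valid for arbitrary discrete $\Gamma$.
\begin{enumerate}
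\item Every ergodic $L$-invariant probability measure on $Z$ is the $H$-invariant probability measure on a closed orbit $xH$. Here $H\supset L$ is the identity component of the stabilizer of the measure.
\item There are only countably many closed connected subgroups $H'\subset G$ such that $\Gamma\cap H'$ is a lattice in $H'$ and some unipotent element of $H'$ acts ergodically on $(\Gamma\cap H')\backslash H'$.
\end{enumerate}

Let $\ha\subset\ga$ be an $\Ad(a_r)$-invariant real subspace. We define $h^+(\ha)$ and $h^-(\ha)$ by requiring that $\Ad(a_r)$ multiplies volumes in $\ha\cap\na$ by $\ee^{h^+(\ha)r}$, and in $\ha\cap\bar\na$ by $\ee^{-h^-(\ha)r}$.

\begin{prop}\label{orbit}
There are $g\in G$ and a closed connected subgroup $H\supset L$ with the following properties. The group $\Delta:=g^{-1}\Gamma g\cap H$ is a lattice in $H$, and $L$ acts ergodically on $\Delta\backslash H$. The Lie algebra $\ha$ of $H$ is $\Ad(a_r)$-invariant, and $h^\pm(\ha)\ge h$.
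\end{prop}
\proof
We decompose $\omega$ into $L$-ergodic components. For almost every $x$ the component of $x$ lives on an orbit $xH_x$ as above. Since $a_1$ commutes with $L$ and preserves $\omega$, the Lie algebras satisfy $\ha_{xa_1}=\Ad(a_{-1})\ha_x$ almost everywhere. The image of $\omega$ under $x\mapsto\ha_x$ is thus a finite $\Ad(a_1)$-invariant measure on the Grassmannians of $\ga$. There every orbit of $\Ad(a_1)$ converges to a fixed point. By Poincar\'e recurrence, almost every $\ha_x$ is invariant under $\Ad(a_1)$, and hence under all $\Ad(a_r)$. (Compare \cite{Mo}.)

By the Mautner phenomenon, a regular unipotent element of $L$ acts ergodically on each component. So for $x=\Gamma g$ the group $H'=gH_xg^{-1}$ belongs to a countable family. For fixed $H'$ the homomorphisms from the Lie algebra $\la$ of $L$ to $\ha'$ form countably many $H'$-conjugacy classes. Indeed, $H^1(\la,\ha')=0$, so each class is open. Two elements $g$ whose homomorphisms $\Ad(g)|_\la$ are conjugate lie in the same double coset $H'g\,C_G(L)$.

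It follows that countably many sets $xH_xC_G(L)$ cover almost all of $Z$. We choose $x_0=\Gamma g$, $H=H_{x_0}$ and compact sets $D\subset H$, $D'\subset C_G(L)$ such that $c:=\omega(x_0DD')>0$. It remains to estimate $h^\pm(\ha)$.

Let $Z_0\supset x_0DD'$ be compact with $\omega(Z\setminus Z_0)<c/2$. By the invariance of $\omega$, the set
$$Y_r:=\{x\in x_0DD'\mid xa_r\in Z_0\}$$
has measure at least $c/2$ for every $r$.

Let $r\ge0$. For any neighbourhood $B$ of $1$ in $H$, the Haar measure of $B\cap a_rBa_{-r}$ is at least a constant times $\ee^{-h^-(\ha)r}$. By comparing volumes, we can cover $D$ by $O(\ee^{h^-(\ha)r})$ sets in each of which any two points $y,y'$ satisfy $y^{-1}y'\in B\cap a_rBa_{-r}$. We also cover $D'$ by finitely many small sets. The elements of $D'$ commute with $a_r$. If $B$ is small enough, we thus obtain a cover of $DD'$ by $O(\ee^{h^-(\ha)r})$ sets in each of which $y^{-1}y'\in Q(r)$.

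So $Y_r$ is covered by $O(\ee^{h^-(\ha)r})$ sets $xQ(r)$ with $x\in Y_r$. Lemma \ref{bowen} gives
$$c/2\le C\,\ee^{(h^-(\ha)-h)r}$$
for all $r\ge0$. Hence $h^-(\ha)\ge h$. The same argument for $r\le0$ shows that $h^+(\ha)\ge h$.
\hB

\subsection{A computation in the Lie algebra}

\begin{lem}\label{alg}
The group $H$ of Proposition \ref{orbit} has a normal subgroup $S(E,F)$ with $\dim E-\dim F\ge k$.
\end{lem}
\proof
Let $\ga_j$ be the sum of the root spaces on which the root takes the value $j$ at $X_0$. Then $\na=\ga_1\oplus\ga_2$ with
$$\ga_1=(V_+\otimes V_0^*)\oplus(V_0\otimes V_-^*)\ ,\qquad\ga_2=V_+\otimes V_-^*\ .$$
The space $\ha$ is invariant under $L$ and $a_r$. The real algebra generated by $SL(V_\pm)$ is ${\rm End}_\F(V_\pm)$. Therefore $\ha\cap\ga_2$ is $0$ or $\ga_2$, and
$$\ha\cap\ga_1=(V_+\otimes B)\oplus(A\otimes V_-^*)$$
for $\F$-subspaces $A\subset V_0$ and $B\subset V_0^*$. The inequality $h^+(\ha)\ge h$ reads
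\begin{equation}\label{dims}
\dim A+\dim B+\dim(\ha\cap\ga_2)\ge d+k-4\ .
\end{equation}

Suppose that $\ha\cap\ga_2=0$. Then $\dim A+\dim B>d-4=\dim V_0$, so $B$ does not annihilate $A$. But then $[V_+\otimes B,A\otimes V_-^*]=\ga_2$, a contradiction. Thus $\ga_2\subset\ha$. In the same way $h^-(\ha)\ge h$ gives $\ga_{-2}\subset\ha$. Hence $\ha$ contains $\sla(W)$, where $W:=V_+\oplus V_-$.

Since $\dim W=4$, the real $\sla(W)$-modules $W$ and $W^*$ are not isomorphic. The isotypic decomposition of $\ha$ is therefore
$$\ha=\sla(W)\oplus(W\otimes B)\oplus(A\otimes W^*)\oplus\mathfrak z\ ,$$
where $\mathfrak z$ centralizes $\sla(W)$. The first three summands are stable under $\mathfrak z$, so they generate an ideal. For $a\in A$, $b\in B$, $v\in W$ and $\xi\in W^*$ we have
$$[a\otimes\xi,v\otimes b]=\xi(v)\,a\otimes b-b(a)\,v\otimes\xi\ .$$
Hence this ideal is the traceless part of $E\otimes F^\perp$, where $E:=W\oplus A$ and $F^\perp:=W^*\oplus B$. By (\ref{dims}),
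$$\dim E-\dim F=\dim A+\dim B+8-d\ge k\ .$$
\hB

\subsection{The quotient $H/S(E,F)$}

\begin{lem}\label{quot}
In Lemma \ref{alg} we have $H=S(E,F)$.
\end{lem}
\proof
Put $S:=S(E,F)$. It contains $L$, and its Levi factor is $SL(m,\F)$ with $m\ge k>d/2$. Since $L$ acts ergodically on $\Delta\backslash H$ and $S$ is normal, $\Delta S$ is dense in $H$. A non-trivial connected Lie group has a non-trivial unitary character or a simple adjoint quotient. We exclude both possibilities for $H/S$.

Let $\chi$ be a unitary character of $H$ which is trivial on $S$, and let $\Delta':=\Delta\cap\ker\chi$. Since $\Delta/\Delta'$ is abelian, $L^2(\Delta'\backslash H)$ has almost invariant vectors. By property (T) it has a non-zero $S$-invariant vector. This is a function on $H_1\backslash H$, where $H_1$ is the closure of $\Delta'S$. The group $H_1$ is normalized by $\Delta S$ and is therefore normal in $H$. By Fubini's theorem $\Delta'$ is a lattice in $H_1$. Consequently $\Delta H_1$ is closed (\cite{Rag}, Thm.~1.13). Being dense, it equals $H$. Since $\Delta$ is countable and $H$ is connected, $H_1=H$. So $\chi$ is trivial.

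Now let $J$ be a simple adjoint quotient of $H/S$, with Lie algebra $\mathfrak j$. Let $H_{\rm am}$ be the amenable radical of $H$. The image $\bar\Delta$ of $\Delta$ in the semisimple group $H/H_{\rm am}$ is a lattice (\cite{Ge} and \cite{Rag}, Cor.~5.17). The image of $S$ is a simple factor locally isomorphic to $SL(m,\F)$. The density of $\Delta S$ shows that $\bar\Delta$ is irreducible.

The image of the amenable group $\Delta\cap H_{\rm am}$ in $J$ is virtually solvable by the Tits alternative. It is normalized by a dense subgroup of $J$, so it is trivial. We obtain a homomorphism $\bar\Delta\to J$ with dense image. By the arithmeticity and superrigidity theorems of Margulis (\cite{Ma}, Ch.~VIII and IX), all simple factors of $\mathfrak j_\C$ are isomorphic to $\sla(m,\C)$.

On the other hand, a Levi subalgebra of $\ha$ containing the block $\sla(m,\F)$ also contains a copy of $\mathfrak j$ which commutes with it. This copy embeds into $\mathfrak{gl}(d-m,\F)$. That is impossible, since $d-m<m$.
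\hB

\section{The values of $\theta$}

\subsection{The gap theorem}

We now drop the assumption (\ref{ass}) and collect the results.

\begin{theorem}\label{main}
Let $d\ge4$, let $\F=\R$ or $\C$, and let $\Gamma\subset SL(d,\F)$ be a discrete subgroup. For every integer $k$ with $\frac{d+3}2\le k\le d$ the following are equivalent.
\begin{enumerate}
\item $\theta(\Gamma)>\frac{d+k-3}{2d-2}$.
\item $k_\Gamma\ge k$.
\item There are subspaces $E,F\subset\F^d$ with $\dim E-\dim F\ge k$ such that $\Gamma\cap S(E,F)$ is a lattice in $S(E,F)$.
\item $\theta(\Gamma)\ge\frac{d+k-2}{2d-2}$.
\end{enumerate}
The values of $\theta$ above $\theta_d$ are exactly the numbers (\ref{values}).
\end{theorem}
\proof
If $k_\Gamma\le k-1$, then Corollary \ref{upper} applies with $k-1$ and contradicts 1. So 1 implies 2. If 2 holds, then $k_\Gamma$ satisfies (\ref{ass}). Proposition \ref{orbit} and Lemmas \ref{alg} and \ref{quot} give 3, since $gS(E,F)g^{-1}=S(gE,gF)$. Lemma \ref{lower} shows that 3 implies 4, and 4 obviously implies 1.

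For the least admissible value $k=\lfloor d/2\rfloor+2$ the bound in 1 is $\theta_d$. Moreover $\theta\le1$ by Corollary \ref{upper}. So the equivalence of 1 and 4 leaves only the values (\ref{values}).

To see that they occur, let $\Gamma$ be the lattice in $S(\F^k,0)$ consisting of the matrices with entries in $\Z$ or $\Z[i]$. It satisfies 3 for $k$. The groups $S(E,F)$ are generated by unipotent one-parameter subgroups, so their lattices are Zariski dense by the Borel density theorem. If $\Gamma\cap S(E,F)$ is a lattice, it follows that $E\subset\F^k$. Thus 3 fails for $k+1$.
\hB

\subsection{Uniform spectral bounds and thin groups}

\begin{kor}\label{kor1}
Let $\Gamma\subset SL(d,\F)$ be discrete. Assume one of the following:
\begin{enumerate}
\item $\Gamma$ has no infinite subgroup with property (T).
\item $\Gamma$ is not a lattice, and no element $\gamma\ne1$ of $\Gamma$ has the eigenvalue $1$.
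\end{enumerate}
Then $\theta(\Gamma)\le\theta_d$. The matrix coefficients of functions in $C_c(\Gamma\backslash G)$ belong to $L^p(G)$ for $p>4$ if $d$ is odd, and for $p>4+\frac4{d-2}$ if $d$ is even. Furthermore,
$$\lambda_0(\Gamma\backslash G/K)\ge\Big(1-\frac{\lfloor d/2\rfloor^2}{(d-1)^2}\Big)\lambda_0(G/K)\ .$$
\end{kor}
\proof
A lattice as in Theorem \ref{main} is infinite and has property (T), by Subsection \ref{sef}. Unless $S(E,F)=G$, all of its elements have the eigenvalue $1$. So in both cases $k_\Gamma\le\lfloor d/2\rfloor+1$, and Corollary \ref{upper} applies.
\hB

The first case includes all groups with the Haagerup property, in particular free groups and surface groups. For the second, take the norm one units of an order in a central division algebra of degree $d$ over $\Q$ which splits over $\R$. Every subgroup of infinite index in this lattice qualifies.

\begin{kor}\label{kor2}
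Let $\Gamma\subset SL(d,\Z)$ be a subgroup. Then at least one of the following holds.
\begin{enumerate}
\item For every $\epsilon>0$ we have $\#\{\gamma\in\Gamma\mid\|\gamma\|\le T\}=O(T^{\theta_d\,d(d-1)+\epsilon})$.
\item For some $k\ge\frac{d+3}2$, the group $\Gamma$ contains a $GL(d,\Q)$-conjugate of a finite index subgroup of the upper left block $SL(k,\Z)$.
\end{enumerate}
\end{kor}
\proof
For the operator norm, $\|\gamma\|\le T$ implies $2\rho(\mu(\gamma))\le d(d-1)\log T$. So 1 holds if $\theta(\Gamma)\le\theta_d$.

Otherwise $\Delta:=\Gamma\cap S(E,F)$ is a lattice, where $k:=\dim E-\dim F\ge\frac{d+3}2$. By Zariski density,
$$E=\sum_{\gamma\in\Delta}(\gamma-1)V\ ,\qquad F=\bigcap_{\gamma\in\Delta}\ker(\gamma-1)\ .$$
So $E$ and $F$ are rational, and the normal form of Subsection \ref{sef} can be reached by a rational change of basis. The integral points of $S(E,F)$ form a discrete group which contains the lattice $\Delta$, necessarily with finite index. This gives 2.
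\hB

\noindent\underline{Remarks:}
\begin{enumerate}
\item For $SL(d,\Z)$ itself the count in Corollary \ref{kor2} has order $T^{d(d-1)}$. Thus the loss in the first alternative is asymptotically a quarter of the exponent.
\item We do not claim that $\theta_d$ is optimal in Corollary \ref{kor1}. Below this value a parameter $\lambda$ may contain two long strings of almost equal length. Then (\ref{rigid}) fails, and the pairs of strings in Theorem \ref{vogan} allow the leading exponents to vary continuously. The construction of Section \ref{asy} does not cover this case.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BK} Y. Benoist and T. Kobayashi. Tempered reductive homogeneous spaces. {\em J. Eur. Math. Soc.} 17 (2015).

\bibitem{BO1} U. Bunke and M. Olbrich. The spectrum of Kleinian manifolds. {\em J. Funct. Anal.} 172 (2000).

\bibitem{BO2} U. Bunke and M. Olbrich. Towards the trace formula for convex-cocompact groups. arXiv:math/0003053.

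\bibitem{BLS} M. Burger, J.-S. Li and P. Sarnak. Ramanujan duals and automorphic spectrum. {\em Bull. Amer. Math. Soc.} 26 (1992).

\bibitem{Co} K. Corlette. Hausdorff dimensions of limit sets I. {\em Invent. Math.} 102 (1990).

\bibitem{EFLO} S. Edwards, M. Fraczyk, M. Lee and H. Oh. Infinite volume and atoms at the bottom of the spectrum. {\em C. R. Math. Acad. Sci. Paris} 362 (2024).

\bibitem{FL} M. Fraczyk and M. Lee. Discrete subgroups with finite Bowen--Margulis--Sullivan measure in higher rank. {\em Geom. Topol.} 29 (2025).

\bibitem{FO} M. Fraczyk and H. Oh. Zariski dense non-tempered subgroups in higher rank of nearly optimal growth. Preprint, 2024.

\bibitem{Ge} A. Geng. When are radicals of Lie groups lattice-hereditary? {\em New York J. Math.} 21 (2015).

\bibitem{He} S. Helgason. {\em Groups and Geometric Analysis}. Academic Press, 1984.

\bibitem{Kn} A. W. Knapp. {\em Representation Theory of Semisimple Groups}. Princeton University Press, 1986.

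\bibitem{Le} E. Leuzinger. Kazhdan's property (T), $L^2$-spectrum and isoperimetric inequalities for locally symmetric spaces. {\em Comment. Math. Helv.} 78 (2003).

\bibitem{LWW} C. Lutsko, T. Weich and L. L. Wolf. Polyhedral bounds on the joint spectrum and temperedness of locally symmetric spaces. arXiv:2402.02530.

\bibitem{Ma} G. A. Margulis. {\em Discrete Subgroups of Semisimple Lie Groups}. Springer, 1991.

\bibitem{Mo} S. Mozes. Epimorphic subgroups and invariant measures. {\em Ergodic Theory Dynam. Systems} 15 (1995).

\bibitem{Oh} H. Oh. Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants. {\em Duke Math. J.} 113 (2002).

\bibitem{Ol} M. Olbrich. Cohomology of convex cocompact groups and invariant distributions on limit sets. arXiv:math/0207301.

\bibitem{Qu} J.-F. Quint. Propri\'et\'e de Kazhdan et sous-groupes discrets de covolume infini. {\em Travaux math\'ematiques} XIV (2003).

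\bibitem{Rag} M. S. Raghunathan. {\em Discrete Subgroups of Lie Groups}. Springer, 1972.

\bibitem{Ra} M. Ratner. On Raghunathan's measure conjecture. {\em Ann. of Math.} 134 (1991).

\bibitem{Ta} M. Tadi\'c. $GL(n,\C)^\wedge$ and $GL(n,\R)^\wedge$. {\em Contemp. Math.} 489 (2009).

\bibitem{Vo} D. A. Vogan. The unitary dual of $GL(n)$ over an archimedean field. {\em Invent. Math.} 83 (1986).

\end{thebibliography}

\end{document}
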